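\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}
\calclayout
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bF}{\mathbf F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The Dirichlet problem for H\"ormander operators with drift]
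{The $L^p$ Dirichlet problem for H\"ormander operators with drift:
a geometric characterization for Lipschitz graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=X_1^2+\dots+X_m^2+X_0$ be any operator with smooth coefficients that
satisfies H\"ormander's condition, with $X_1,\dots,X_m$ linearly independent.
Let $\Omega$ be the region above a graph that is Lipschitz in the geometry of
$L$. We prove that the $L^p$ Dirichlet problem in $\Omega$ is locally solvable
for some finite $p$ if and only if the Jones $\beta$-numbers of the graph
satisfy a square Carleson condition. We also show that the Jones square
function decides, at almost every point, whether $L$-harmonic measure is
singular. No group structure is assumed. For the heat operator the equivalence
is the combination of the theorems of Lewis--Murray and
Bortz--Hofmann--Martell--Nystr\"om. For kinetic operators it identifies the
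boundary regularity that is necessary for $L^p$ solvability. The proofs use
neither a boundary Harnack principle nor the doubling of harmonic measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We determine which Lipschitz graph domains admit a solution of the Dirichlet
problem with $L^p$ data, for every hypoelliptic operator
\begin{equation}\label{eq:L}
L=X_1^2+\dots+X_m^2+X_0
\end{equation}
with smooth coefficients and linearly independent $X_1,\dots,X_m$. We assume
only that $X_0,\dots,X_m$ and their commutators span the tangent space. The
drift $X_0$ may be needed for this. Examples include the heat operator of any
bracket generating distribution, the Kolmogorov operator
$\Delta_v+v\cdot\nabla_y-\partial_t$, and the Langevin operator
$\Delta_v+v\cdot\nabla_y-(v+\nabla V(y))\cdot\nabla_v$.

For the Laplacian every Lipschitz domain is admissible, by Dahlberg's theorem
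\cite{D}. For the heat operator, Kaufman and Wu \cite{KW} found Lip$(1,1/2)$
graphs on which caloric measure is singular. Lewis and Murray \cite{LM} proved
$L^p$ solvability when the graph also has half a time derivative in BMO (see
also \cite{HL}). That condition is equivalent to parabolic uniform
rectifiability, which is a Carleson condition on $\beta$-numbers. Bortz,
Hofmann, Martell and Nystr\"om \cite{BHMN1} proved that it is necessary, and
then extended the necessity beyond graphs \cite{BHMN2}. Related results for the
heat equation appear in \cite{BHHW} and \cite{BEFS}.

Much less is available when the diffusion degenerates. For sums of squares,
$L^p$ solvability was obtained under an outer ball condition in \cite{CGN}, and
for flag domains of the first Heisenberg group by Orponen and Villa \cite{OV},
who asked about general intrinsic Lipschitz graphs. For the Kolmogorov
operator, the $A_\infty$ theorems of Nystr\"om \cite{N1} and
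Litsg\aa rd--Nystr\"om \cite{LN} assume a Carleson condition. They also assume
that the graph is independent of one position variable, so that the boundary
Harnack theory of \cite{NP} applies. See \cite{N2} for a recent extension of
that theory. We know of no published necessity theorem for a kinetic operator.

Our main result is the following. The definitions are in
Section~\ref{s:prelim}. In brief, $\Sigma$ is a graph in the direction $X_1$
with a cone condition for the control distance of $L$, $\sigma$ is its natural
surface measure, and $\omega^x$ is $L$-harmonic measure. The number
$\beta(q,r)$ is the normalized mean square distance from the surface ball
$\Delta(q,r)$ to a hyperplane that involves only the $m$ diffusive
coordinates.

\begin{theorem}\label{t:main}
Let $L$ be as above. Suppose that near $0\in\partial\Omega$ the open set
$\Omega$ is the region above an $L$-Lipschitz graph $\Sigma$. The following are
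equivalent.
\begin{enumerate}
\item[(i)] For some $p<\infty$, the $L^p$ Dirichlet problem for $L$ in $\Omega$
is solvable near $0$.
\item[(ii)] For some $p<\infty$, the Poisson kernels satisfy the bound
\eqref{eq:poisson} near $0$.
\item[(iii)] There is $C$ such that, for all $z\in\Sigma$ near $0$ and all
small $R$,
\begin{equation}\label{eq:carleson}
\int_{\Delta(z,R)}\int_0^R\beta(q,r)^2\,\frac{dr}{r}\,d\sigma(q)
\le C\,\sigma(\Delta(z,R)).
\end{equation}
\item[(iv)] For some $p<\infty$, the $L^p$ Dirichlet problem for
$X_1^2+\dots+X_m^2-X_0$ in $\Omega$ is solvable near $0$.
\end{enumerate}
The exponents, constants and neighborhoods in each statement depend only on
those in any other, and on the structural constants.
\end{theorem}

There is also a pointwise version, valid for every $L$-Lipschitz graph. Fix a
small $r_0$ and put $J(q)=\int_0^{r_0}\beta(q,r)^2\,dr/r$.

\begin{theorem}\label{t:pointwise}
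There is a surface ball $\Delta_0$ centered at $0$ with the following
properties.
\begin{enumerate}
\item[(a)] For every $x\in\Omega$, the restriction of $\omega^x$ to
$\Delta_0\cap\{J=\infty\}$ is singular with respect to $\sigma$.
\item[(b)] If $E\subset\Delta_0\cap\{J<\infty\}$ is a Borel set with
$\sigma(E)>0$, then $\omega^x(E)>0$ for some $x\in\Omega$.
\end{enumerate}
\end{theorem}

When $L$ is invariant under the translations and dilations of a homogeneous
group, Theorem~\ref{t:main} becomes global. We state the kinetic case.

\begin{corollary}\label{c:kolm}
Let $L=\Delta_v+v\cdot\nabla_y-\partial_t$ on $\R^m\times\R^m\times\R$, and let
$\Omega=\{v_1>\psi(v_2,\dots,v_m,y,t)\}$ be bounded by an entire $L$-Lipschitz
graph. The $L^p$ Dirichlet problem in $\Omega$ is solvable for some $p<\infty$
if and only if \eqref{eq:carleson} holds for all $z\in\Sigma$ and $R>0$.
\end{corollary}

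For the heat operator, \eqref{eq:carleson} is parabolic uniform
rectifiability, so we obtain new proofs of the graph theorems of \cite{LM} and
\cite{BHMN1}. For the sub-Laplacian of the Heisenberg group $\mathbb H^n$ it is
the strong geometric lemma. By work of Chousionis, Li and Young
\cite{CLY1,CLY2}, intrinsic Lipschitz graphs satisfy it uniformly when
$n\ge2$, but not when $n=1$. Our results concern graphs only, so they do not
contain \cite{BHMN2}. They give no explicit value of $p$.

The proof in \cite{BHMN1} rests on a square function estimate for the Green
function $G$. That estimate is obtained by differentiating the equation, and
the argument uses the backward Harnack inequality and the doubling of caloric
measure. For \eqref{eq:L} the functions $X_jG$ are not solutions, and the other
two tools are not available. We therefore argue differently in both
directions.

For necessity we compare $\omega$ with the measures $X_j1_\Omega$. All of these
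have square summable oscillation in a negative Sobolev norm. Where $G$ is close
to an affine function, the difference approximately solves a Neumann problem.
Flatness then improves, with an error that is linear in the oscillation. A
touching argument shows that $G$ is flat somewhere in every ball, and the two
facts combine to give \eqref{eq:carleson}. Improvement of flatness and touching
are classical in free boundary theory \cite{AC,CS,DeS}. Our oscillation
coefficients are relatives of Tolsa's $\alpha$-numbers \cite{T}, and the
interplay of flat and non-flat cubes recalls \cite{NTV}.

For sufficiency we construct a function $g$, comparable to the distance to
$\Sigma$, for which $L^*g$ is essentially the horizontal divergence of a field
of size $\beta$. We then test the equation for $\log u$ against $g$. This takes
the place of the change of variables and the integration by parts of Kenig and
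Pipher \cite{KP}. It is close in spirit to Feneuil's use of divergence free
fields \cite{F}. The last step follows an idea of Bennewitz and Lewis
\cite{BL}.

Section~\ref{s:prelim} contains definitions and standard facts, and
Section~\ref{s:boundary} contains the boundary estimates.
Sections~\ref{s:setup} and~\ref{s:square} prove the estimate behind necessity,
and Section~\ref{s:green} proves the one behind sufficiency. The theorems are
deduced in Section~\ref{s:final}. Appendix~\ref{s:app} treats the Neumann
problem.

\section{Preliminaries}\label{s:prelim}

\subsection{The operator and its metric}
The fields $X_0,\dots,X_m$ are smooth on an open set $\mathcal U\subset\R^N$
containing $0$, where $N\ge2$ and $m\ge 1$. We give weight $1$ to
$X_1,\dots,X_m$ and weight $2$ to $X_0$. The weight $|P|$ of a word
$P=X_{i_1}\cdots X_{i_k}$, and the weight $|I|$ of an iterated commutator
$X_I$, are the sums of the weights of their letters. Fix $k_*\ge2$ such that
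the $X_I$ with $|I|\le k_*$ span $\R^N$ near $0$. We write
$\nabla=(X_1,\dots,X_m)$.

The distance $d(x,y)$ is the infimum of those $r$ for which $x$ and $y$ are
joined by an absolutely continuous curve $\gamma:[0,1]\to\mathcal U$ with
$\gamma'=\sum_{|I|\le k_*}a_I(t)X_I(\gamma)$ and $|a_I|\le r^{|I|}$. Its open
balls are denoted $B(x,r)$.

We use coordinates near $0$ in which $X_1=\partial_{x_1}$ and the matrix
$(X_ix_j)_{1\le i,j\le m}$ is invertible. Let $\cA$ be the space of functions
$\ell=a\cdot(x_1,\dots,x_m)+b$, and put $[\ell]=|a|\approx|\nabla\ell|$. Given
$f\in C^2$ and a point $x$, exactly one $\ell\in\cA$ satisfies $\ell(x)=f(x)$
and $\nabla\ell(x)=\nabla f(x)$. Differentiating along the curves that define
$d$ gives
\begin{equation}\label{eq:taylor}
|f-\ell|\lesssim\|f\|_{C^2}\,r^2\quad\text{on }B(x,r).
\end{equation}

\subsection{Lipschitz graphs and $\beta$-numbers}
Let $U$ be a small open box centered at $0$. Let $\psi$ be a continuous
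function of $x'=(x_2,\dots,x_N)$ with $\psi(0)=0$, and let
$\Sigma=\{x\in U:x_1=\psi(x')\}$. We consider an open set
$\Omega\subset\mathcal U$ with $\Omega\cap U=\{x\in U:x_1>\psi(x')\}$. Put
$\delta(x)=d(x,\Sigma)$ and $\Delta(q,r)=B(q,r)\cap\Sigma$.

\begin{definition}
The graph $\Sigma$ is \emph{$L$-Lipschitz}, with constant $\kappa\in(0,1]$, if
$\delta(q+te_1)\ge\kappa|t|$ whenever $q\in\Sigma$ and $q+te_1\in U$.
\end{definition}

This is the usual cone condition. It gives Lip$(1,1/2)$ graphs for the heat
operator and intrinsic Lipschitz graphs in Carnot groups. Every $x$ near $0$
can be written as $x=\hat x+h(x)e_1$ with \emph{foot} $\hat x\in\Sigma$, and
$\kappa|h|\le\delta\le|h|$. Let $\sigma$ be the image of $dx'$ on $\Sigma$, and
define
\[
\beta(q,r)=\inf_{\ell\in\cA,\ [\ell]=1}
\Big(\fint_{\Delta(q,r)}\frac{\ell^2}{r^2}\,d\sigma\Big)^{1/2}\lesssim1.
\]
By \eqref{eq:taylor}, other admissible coordinates change $\beta$ only by a
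bounded factor and by $O(r)$. This does not affect \eqref{eq:carleson}.

\subsection{The Dirichlet problem}
Let $Z_t$ be the diffusion generated by $L$, killed if it leaves $\mathcal U$,
and let $\tau$ be its exit time from $\Omega$. For $E\subset\Sigma$ we put
$\omega^x(E)=\mathbb P^x(\tau<\infty,\ Z_\tau\in E)$. For bounded Borel $f$,
the function $u_f(x)=\int f\,d\omega^x$ is a smooth solution of $Lu=0$ in
$\Omega$ (see \cite{Bo}). By Lemma~\ref{l:exit} below, it attains continuous
data continuously.

We say that the \emph{$L^p$ Dirichlet problem is solvable near $0$} if there
are $R_0>0$ and $C$ such that, with $\Delta_0=\Delta(0,R_0)$,
\[
\|N_*u_f\|_{L^p(\Delta_0,\sigma)}\le C\|f\|_{L^p(\sigma)}
\quad\text{for all }f\in C_c(\Delta_0).
\]
Here $N_*u(q)=\sup\{|u(x)|:x\in\Omega,\ d(x,q)<2\delta(x)<2R_0\}$. In
Corollary~\ref{c:kolm} we take $R_0=\infty$. Statement (ii) of
Theorem~\ref{t:main} means that for some $R_0$ and all
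$x\in\Omega\cap B(0,R_0)$ we have $\omega^x=k^x\sigma$ on $\Delta_0$, with
\begin{equation}\label{eq:poisson}
\|k^x\|_{L^{p'}(\Delta_0,\sigma)}\le C\,\sigma(\Delta(\hat x,\delta(x)))^{-1/p}.
\end{equation}

\subsection{A normalization}
The formal adjoint of $L$ has a smooth positive null solution $\mathfrak m$
near $0$. One finds it by solving a Dirichlet problem on a small domain
\cite{Bo}. We shrink $U$ and put $d\mu=\mathfrak m\,dx$. Let
$\dv\bF=-\sum_jX_j^*F_j$, with adjoints taken in $L^2(\mu)$. Thus
$\dv\bF-\sum_jX_jF_j=O(|\bF|)$.

Then $L=\dv\nabla+X_0'$, where $X_0'-X_0$ is a smooth combination of
$X_1,\dots,X_m$ and $X_0'$ is divergence free for $\mu$. Replacing $X_0$ by
$X_0'$ changes $d$ to a locally equivalent metric. We also replace $\sigma$ by
$\mathfrak m\sigma$. From now on, therefore,
\begin{equation}\label{eq:divform}
L=\dv\nabla+X_0,\qquad L^*=\dv\nabla-X_0 .
\end{equation}
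Solid integrals are taken with respect to $\mu$.

\subsection{Scaling}
We use the theorem of Nagel, Stein and Wainger in the following form.

\begin{lemma}\label{l:scaling}
The measure $\mu$ is doubling on small balls. Let $A\ge1$, let $x$ be near $0$,
and let $r$ be small. There is a diffeomorphism $\Phi$ from a cube $\mathbb B$
centered at $0\in\R^N$ onto a neighborhood of $x$, with $\Phi(0)=x$ and
$B(x,Ar)\subset\Phi(\frac12\mathbb B)$, such that the following hold. The cube
and all bounds depend only on $A$ and $L$.
\begin{enumerate}
\item[(a)] The pull-back of each $r^{|I|}X_I$ is bounded in every $C^k$, and
those with $|I|\le k_*$ span uniformly. The density of
$\Phi^*\mu/\mu(B(x,r))$ is bounded below, and bounded in every $C^k$.
\item[(b)] For $j\le m$ we have $x_j(\Phi(\xi))=x_j(x)+r\xi_j$, and $rX_1$
pulls back to $\partial_{\xi_1}$.
\item[(c)] On $\frac12\mathbb B$ we have
$|\xi-\tilde\xi|\lesssim r^{-1}d(\Phi(\xi),\Phi(\tilde\xi))
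\lesssim|\xi-\tilde\xi|^{1/k_*}$.
\end{enumerate}
\end{lemma}

Doubling, (a) and (c) are in \cite{NSW}, with the higher derivative bounds in
\cite{St}. To arrange (b), note that in their chart the functions
$(x_j-x_j(x))/r$, $j\le m$, are bounded in every $C^k$ and have uniformly
independent differentials. Complete those with $j\ge2$ to coordinates on the
zero set of the first, and extend by the flow of $X_1$. This shrinks the chart
by a fixed factor, which we compensate by starting from a larger multiple of
$r$.

To \emph{rescale at $(x,r)$} means to work in this chart with the fields
$r^{|I|}X_I$. We then divide distances, Green functions and elements of $\cA$
by $r$. We divide $\mu$ by $\mu(B(x,r))$, and measures on $\Sigma$ by
$\mu(B(x,r))/r$. After rescaling, if $[\ell]\lesssim1$, then $X_iX_j\ell$,
$X_0\ell$ and $L^*\ell$ are $O(r)$ in every $C^k$.

If we rescale along a sequence with $r_n\to0$, a subsequence of the fields and
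measures converges smoothly to a \emph{model}. In a model, the fields satisfy
H\"ormander's condition and are divergence free, and all commutators of weight
greater than $k_*$ vanish. Moreover $X_i\xi_j$ is constant and $X_0\xi_j=0$ for
$1\le i,j\le m$. If the centers lie on $\Sigma$, then (c) and the cone
condition show that the rescaled graph functions are uniformly H\"older. We may
then assume that they converge uniformly.

We record some consequences. There are cutoffs $\zeta$ adapted to any ball of
radius $r$, with $|P\zeta|\lesssim r^{-|P|}$. By (b) and (c),
\begin{equation}\label{eq:flow}
d(y+te_1,\tilde y+te_1)\lesssim\eps^{1/k_*}r
\quad\text{if }d(y,\tilde y)\le\eps r\le r\text{ and }|t|\le r.
\end{equation}
Comparing balls with unions of segments parallel to $e_1$ gives
\begin{equation}\label{eq:sigma}
\sigma(\Delta(q,r))\approx\mu(B(q,r))/r .
\end{equation}
In particular $\sigma$ is doubling. Approximate $1_\Omega$ by
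$1_\Omega\min(\delta/t,1)$ and let $t\to0$. Since $\nabla\delta$ is bounded, we
obtain a bounded function $\nu=(\nu_1,\dots,\nu_m)$ on $\Sigma$, with
$\nu_1=1$, such that
\begin{equation}\label{eq:gauss}
\int_\Omega\dv\bF=-\int\bF\cdot\nu\,d\sigma
\quad\text{for smooth }\bF\text{ supported near }0.
\end{equation}

\begin{lemma}\label{l:transv}
Let $\ell\in\cA$ satisfy $[\ell]=1$ and
$\fint_{\Delta(q,2r)}\ell^2d\sigma\le\eps^2r^2$. Then
$\sup_{\Delta(q,r)}|\ell|\le o(1)r$ as $\eps\to0$, and $|X_1\ell|\gtrsim1$ if
$\eps$ is small.
\end{lemma}

\begin{proof}
The first claim holds because $\ell$ is Lipschitz and $\sigma$ is doubling. For
small $c$, all points $y$ of $B(q+cre_1,\kappa cr)$ have their feet in
$\Delta(q,r)$. On this ball $\ell(y)=\ell(\hat y)+h(y)X_1\ell$, while the
oscillation of $\ell$ is $\gtrsim r$.
\end{proof}

\subsection{Interior estimates}
Let $Lu=0$ or $L^*u=0$ in $B(x,r)$, and let $v=u-\ell$ with $\ell\in\cA$. For
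every word $P$, including the empty one,
\begin{align}
\sup_{B(x,r/2)}r^{|P|}|Pv|&\lesssim_P\fint_{B(x,r)}|v|+r^2[\ell],
\label{eq:int1}\\
\osc_{B(x,r/2)}v&\lesssim r\Big(\fint_{B(x,r)}|\nabla v|^2\Big)^{1/2}+r^2[\ell].
\label{eq:int2}
\end{align}
Indeed, the subelliptic estimates \cite{H,K} hold uniformly in the charts of
Lemma~\ref{l:scaling}. They bound interior $C^k$ norms of $v$ by derivatives of
$Lv$ (or $L^*v$) and by any negative Sobolev norm of $v$. This gives
\eqref{eq:int1}. For \eqref{eq:int2}, the equation expresses $X_0v$ through
$\dv\nabla v$ and a term of size $[\ell]$. So every $X_Iv$, and hence every
first derivative of $v$, is bounded in a negative Sobolev norm in terms of the
right side of \eqref{eq:int2}. The same is then true of $v$ minus a constant,
and we apply the subelliptic estimates again.

\subsection{Dyadic cubes and constants}
We use the finitely many adjacent systems of dyadic cubes on $\Sigma$ from
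\cite{HK}. A cube $Q$ of size $r_Q$ satisfies
$\Delta(z_Q,cr_Q)\subset Q\subset\Delta(z_Q,Cr_Q)$. Every surface ball lies in
a cube of comparable size from one of the systems. Unless stated otherwise,
cubes belong to the first system.

The \emph{structural constants} are $L$, $U$ and $\kappa$. Implicit constants
may depend on them. Throughout, points lie in a small structural neighborhood
of $0$ and radii are small, so that all the balls we use are contained in $U$.

\section{Boundary estimates in $L$-Lipschitz domains}\label{s:boundary}

The two lemmas on hitting probabilities below hold for the diffusions of both
$L$ and $L^*$. We need a simple case of the support theorem \cite{SV}. Let
$\eps>0$ and $|t|\le r$. With probability at least $c(\eps)>0$, the diffusion
started at $x$ reaches $B(x+te_1,\eps r)$ before time $r^2$ while staying
within $\eps r$ of the segment $[x,x+te_1]$. To see the uniformity, rescale at
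$(x,r)$ and use Girsanov's theorem to add a large drift $\pm KX_1$ during a
time at most $1/K$. We call this the \emph{tube estimate}.

\begin{lemma}\label{l:exit}
Let $q\in\Sigma$, and let $x\in\Omega$ satisfy $d(x,q)\le r$. With probability
at least $c$, the diffusion from $x$ exits $\Omega$ before time $Cr^2$ and
before leaving $B(q,Cr)$. For some $\gamma\in(0,1)$ and all $\rho>r$, the
probability that it leaves $B(q,\rho)$ before $\tau$ is
$\lesssim(r/\rho)^\gamma$. From any starting point, the expected time spent in
$B(q,r)$ before $\tau$ is $\lesssim r^2$.
\end{lemma}

\begin{proof}
The ball $B(\hat x-re_1,\kappa r)$ is disjoint from $\Omega$, so the tube
estimate gives the first claim. The others follow by iteration, using the
strong Markov property.
\end{proof}

The diffusion need not be able to reach all points near its starting point. The
next lemma is our substitute for Harnack chains.

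\begin{lemma}\label{l:access}
Let $x\in\Omega$ and $r=\delta(x)$. There is $z\in\Sigma\cap B(x,Cr)$ with the
following property. For every $\eps>0$, and every $y\in\Omega\cap B(z,cr)$ with
$\delta(y)\ge\eps r$, the diffusion from $x$ has probability at least
$c(\eps)>0$ of hitting $B(y,\eps r/2)$ before it leaves $\Omega\cap B(x,Cr)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the occupation measure of the diffusion started at $x$ and
killed on leaving $B(x,r/2)$. By It\^o's formula and hypoellipticity, it has a
density which is a smooth adjoint solution in $B(x,r/2)\setminus\{x\}$. Apply
It\^o's formula to a cutoff and to convex functions of $x_1$, noting that
$|\nabla x_1|\ge1$. This gives
\[
\Gamma(B(x,r/4))\gtrsim r^2,\qquad
\Gamma(B(x,\eta r))\lesssim\eta r^2\quad(0<\eta\le1),
\]
and shows that the expected exit time from $B(x,r/2)$ is $\lesssim r^2$ from
any point. Fix $\eta$ small. The density is then $\gtrsim r^2/\mu(B(x,r))$ at
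some $x^*\in B(x,r/4)\setminus B(x,\eta r)$. By \eqref{eq:int1}, it has such a
lower bound on a ball $B^*=B(x^*,c^*r)$. Therefore any ball of radius $\eps'r$
in $B^*$ is hit before killing with probability at least $c(\eps')$.

Let $z$ be the foot of $x^*$. By \eqref{eq:flow}, if $c$ is small and
$y\in B(z,cr)$, then $y^*=y+h(x^*)e_1\in B(x^*,c^*r/2)$. The segment from $y^*$
down to $y$ stays at distance at least $\kappa\eps r$ from $\Sigma$. So the
diffusion can first hit a very small ball around $y^*$, and then follow the
segment by the tube estimate.
\end{proof}

We turn to Green functions. For this purpose we replace $\Omega$ by
$\Omega\cap U$, which can only decrease $\omega^x$ on $\Sigma$. Let
$0\le\phi\in C_c^\infty(\Omega)$, and let $Z^*$ be the diffusion of $L^*$. Put
\begin{equation}\label{eq:Gdef}
G(y)=\mathbb E^y\int_0^{\tau}\phi(Z^*_t)\,dt,\qquad
\omega=\int\omega^x\phi(x)\,d\mu(x),
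\end{equation}
and let $G=0$ outside $\Omega$. The function $G$ is bounded, and it solves
$L^*G=0$ in $\Omega\setminus\supp\phi$. By Lemma~\ref{l:exit} it vanishes
continuously on $\Sigma$.

By \eqref{eq:divform} the two diffusions are time reversals of each other with
respect to $\mu$, so their Green operators in $\Omega$ are adjoint. (Cut off
the coefficients outside a neighborhood of $\overline U$. The semigroups are
then adjoint, up to a Feynman--Kac factor which equals $1$ on paths in $U$. So
the laws of the paths are reversed, and the event that a path stays in $\Omega$
is invariant under reversal.) It\^o's formula now gives
\begin{equation}\label{eq:riesz}
\int\varphi\,d\omega=\int G\,L\varphi,\qquad
\varphi\in C_c^\infty(U\setminus\supp\phi).
\end{equation}

\begin{lemma}\label{l:green}
Let $q\in\Sigma$, and suppose that $B(q,Cr)$ is disjoint from $\supp\phi$. Then
\begin{gather}
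\sup_{B(q,\rho)}G\lesssim(\rho/r)^\gamma\sup_{B(q,r)}G\qquad(\rho<r),
\label{eq:holder}\\
\frac{\omega(\Delta(q,r/2))}{\sigma(\Delta(q,r))}\lesssim
\frac1r\fint_{B(q,r)}G\le\frac1r\sup_{B(q,r)}G
\lesssim\frac{\omega(\Delta(q,Cr))}{\sigma(\Delta(q,r))}.\label{eq:cfms}
\end{gather}
Moreover $\nabla G\in L^2(B(q,r))$ in the sense of distributions, and for
$\eta\in C_c^\infty(B(q,r))$,
\begin{equation}\label{eq:energyG}
\int\nabla G\cdot\nabla(G\eta)=\frac12\int G^2X_0\eta .
\end{equation}
In particular $\int_{B(q,r/2)}|\nabla G|^2\lesssim r^{-2}\int_{B(q,r)}G^2$.
\end{lemma}

\begin{proof}
Lemma~\ref{l:exit} gives \eqref{eq:holder}, and \eqref{eq:riesz} gives the
first inequality in \eqref{eq:cfms}. By duality, $\int_{B(q,2r)}G$ is the
expected time that $Z$, started from $\phi\,d\mu$, spends in $B(q,2r)$. By
Lemma~\ref{l:exit} this is $\lesssim r^2$ times the mass of the paths which hit
that ball. That mass is $\lesssim\omega(\Delta(q,Cr))$, by the same lemma.

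It remains to bound the supremum by the mean. Choose $n_0$ such that
$\mu(B(y,t))\gtrsim(t/r)^{n_0}\mu(B(q,2r))$ for $y\in B(q,2r)$ and $t\le r$.
Choose $y$ that maximizes $(2r-d(y,q))^{n_0}G(y)$ up to a factor $2$, and put
$t=r-d(y,q)/2$. Then $G\le2^{n_0+1}G(y)$ on $B(y,t)$. Unless $G(y)=0$,
\eqref{eq:holder} forces $\delta(y)\gtrsim t$. So \eqref{eq:int1} gives
$t^{n_0}G(y)\lesssim r^{n_0}\fint_{B(q,2r)}G$, and \eqref{eq:cfms} follows.

Finally, test the equation with $(G-t)_+\eta$, which has compact support in
$\Omega$. This gives \eqref{eq:energyG} for $(G-t)_+$, and hence a Caccioppoli
inequality that is uniform in $t$. Let $t\to0$.
\end{proof}

\section{Preliminary arguments for necessity}\label{s:setup}

This section and the next prove the following proposition. It does not assume
that $\omega$ is absolutely continuous.

\begin{proposition}\label{p:nec}
Let $G$ and $\omega$ be as in \eqref{eq:Gdef}, with $\delta\ge R$ on
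$\supp\phi$. Let $F\subset\Sigma$ be compact, and suppose that
\[
M^{-1}\le\frac{\omega(\Delta(q,r))}{\sigma(\Delta(q,r))}\le M
\qquad(q\in F,\ 0<r\le R).
\]
Then, with $F_R=\{q\in\Sigma:d(q,F)<R\}$,
\[
\int_F\int_0^R\beta(q,r)^2\,\frac{dr}r\,d\sigma(q)\le C(M)\,\sigma(F_R).
\]
\end{proposition}

Until the end of Section~\ref{s:square}, constants may depend on $M$, and all
radii are at most $cR$. The omitted scales contribute $O(\sigma(F))$. By
\eqref{eq:cfms},
\begin{equation}\label{eq:nondeg}
\fint_{B(q,r)}G\approx\sup_{B(q,r)}G\approx r\qquad(q\in F).
\end{equation}

\subsection{The excess}
For $q\in\Sigma$, define
\[
\cE(q,r)^2=\min_{\ell\in\cA}\ \frac1{\mu(B(q,r))}\int_{\Omega\cap B(q,r)}
\big(|\nabla(G-\ell)|^2+r^{-2}(G-\ell)^2\big).
\]
By Lemma~\ref{l:green}, $\cE(q,r)\lesssim1$ for $q\in F$. For a Lipschitz
function $f$ on $\Sigma$ supported in $\Delta(q,r)$, we use the
$H^{1/2}$ norm
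\[
\|f\|_{q,r}^2=\frac1{\mu(B(q,r))}\Big(\frac1r\int f^2d\sigma+
\iint_{d(z,z')<r}\frac{|f(z)-f(z')|^2}{\mu(B(z,d(z,z')))}\,
d\sigma(z)\,d\sigma(z')\Big).
\]
By \eqref{eq:sigma}, it is bounded by a multiple of
$r^{-1}\sup|f|+\operatorname{Lip}f$.

\begin{lemma}\label{l:trace}
Let $q\in F$, rescale at $(q,r)$, and let $\ell$ realize $\eps=\cE(q,r)$. Then
$[\ell]\lesssim1$ and $\int_{\Delta(q,3/4)}\ell^2d\sigma\lesssim\eps^2$. If
$\eps$ is small, then $[\ell]\approx1$. Hence, in the original variables,
$\beta(q,r/2)\lesssim\cE(q,r)$. Finally, for every smooth $\eta$ supported in
$B(q,1/2)$,
\[
\|\ell\eta\|_{q,1}\lesssim_\eta\eps+r .
\]
\end{lemma}

\begin{proof}
Put $v=G-\ell$, so that $v=-\ell$ on $\Sigma$. The bound on $[\ell]$ follows
from \eqref{eq:nondeg}. The $L^2$ bound follows by integrating $X_1v$ along
segments of length $1/4$. If $\eps$ and $[\ell]$ were both small, then $\ell$
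would be small on $B(q,1)$, and so would the mean of $G$. This contradicts
\eqref{eq:nondeg}. The bound for $\beta$ follows, as it is trivial when $\eps$
is not small.

For the last claim, it suffices to bound the double integral for $v$ over pairs
$z,z'\in\Delta(q,5/8)$ with $d(z,z')$ less than a small constant. The other
terms are controlled by the $L^2$ bound. Let $d(z,z')\approx\rho$, with $\rho$
dyadic. By \eqref{eq:flow}, for a large structural $K$ the points
$y=z+K\rho e_1$ and $y'=z'+K\rho e_1$ satisfy $d(y,y')<\delta(y)/4$. Put
$I_\rho(z)=\int_0^{K\rho}|X_1v(z+te_1)|\,dt$. Then \eqref{eq:int2} gives
\[
|v(z)-v(z')|\lesssim I_\rho(z)+I_\rho(z')+
\rho\Big(\fint_{B(y,\delta(y)/2)}|\nabla v|^2\Big)^{1/2}+r\rho^2 .
\]
By \eqref{eq:sigma} and symmetry, the double integral is at most a multiple of
\[
\sum_\rho\int\Big(\frac{I_\rho(z)^2}{\rho}
+\rho\fint_{B(y,\delta(y)/2)}|\nabla v|^2+r^2\rho^3\Big)d\sigma(z).
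\]
The first sum is $\lesssim\eps^2$ by Hardy's inequality on each line. The
second is $\lesssim\eps^2$ by Fubini's theorem, since $\delta\approx\rho$ on
the balls involved.
\end{proof}

\subsection{Two identities}
For $\ell\in\cA$, put $v=G-\ell$ in $\Omega$ and
$\lambda_\ell=\omega-(\nabla\ell\cdot\nu)\sigma$. For smooth $\varphi$ and
$\eta$ supported away from $\supp\phi$ we have
\begin{align}
\int_\Omega\nabla v\cdot\nabla\varphi
&=-\int\varphi\,d\lambda_\ell+\int_\Omega
\big(vX_0\varphi+X_0(\ell\varphi)+\varphi L^*\ell\big),\label{eq:weak}\\
\int_\Omega\nabla v\cdot\nabla(v\eta)
&=\int\ell\eta\,d\lambda_\ell+\int_\Omega
\big(\tfrac12v^2X_0\eta-\tfrac12X_0(\ell^2\eta)+v\eta L^*\ell\big).
\label{eq:energy}
\end{align}
The first is the difference of \eqref{eq:riesz} and \eqref{eq:gauss}, the
latter with $\bF=\varphi\nabla\ell$. For the second, \eqref{eq:energyG},
\eqref{eq:riesz} and \eqref{eq:gauss} give
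\begin{align*}
\int_\Omega\nabla G\cdot\nabla(v\eta)
&=\int\ell\eta\,d\omega+\int_\Omega\big(\tfrac12G^2X_0\eta-GX_0(\ell\eta)\big),\\
\int_\Omega\nabla\ell\cdot\nabla(v\eta)
&=\int\ell\eta\,\nabla\ell\cdot\nu\,d\sigma-\int_\Omega v\eta\dv\nabla\ell .
\end{align*}
Subtract, and use
$\frac12G^2X_0\eta-GX_0(\ell\eta)
=\frac12v^2X_0\eta-\frac12X_0(\ell^2\eta)-v\eta X_0\ell$.

\subsection{Oscillation of the boundary measures}
For a signed measure $\lambda$ on $\Sigma$, define
\[
\alpha_\lambda(q,r)=\inf_{c\in\R}\ \sup_f\
\frac{|\int f\,d(\lambda-c\sigma)|}{\mu(B(q,r))\,\|f\|_{q,r}},
\]
where $f$ ranges over the Lipschitz functions supported in $\Delta(q,r)$. Put
\[
\alpha(q,r)=\alpha_\omega(q,r)+\sum_{j=1}^m\alpha_{\nu_j\sigma}(q,r)+r .
\]

\begin{lemma}\label{l:alpha}
Let $A\ge1$. Let $\cT$ be a family of cubes that meet $F$ and satisfy
$Ar_Q\le cR$, and choose $q_Q\in Q\cap F$. Then
\[
\sum_{Q\in\cT}\alpha(q_Q,Ar_Q)^2\sigma(Q)\lesssim_A\sigma(F_R).
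\]
\end{lemma}

\begin{proof}
The term $r$ is harmless. Fix one of the adjacent systems. For a cube $S$, let
$D_S\lambda$ be the martingale difference
\[
D_S\lambda=\sum_{S'\text{ child of }S}
\Big(\frac{\lambda(S')}{\sigma(S')}-\frac{\lambda(S)}{\sigma(S)}\Big)1_{S'} .
\]
Write $D_Sf=D_S(f\sigma)$. Suppose $\Delta(q,r)\subset Q'$ with
$r_{Q'}\approx r$, and let $c=\lambda(Q')/\sigma(Q')$. For $f$ as above,
\[
\int f\,d(\lambda-c\sigma)=\sum_{S\subset Q'}\int D_Sf\,D_S\lambda\,d\sigma .
\]
We have
$\|D_Sf\|_2^2\le\sigma(S)^{-1}\int_S\int_S|f(z)-f(z')|^2d\sigma\,d\sigma$. With
\eqref{eq:sigma}, this gives
$\sum_Sr_S^{-1}\|D_Sf\|_2^2\lesssim\mu(B(q,r))\|f\|_{q,r}^2$. By the
Cauchy--Schwarz inequality,
\[
\alpha_\lambda(q,r)^2\sigma(Q')\lesssim
\sum_{S\subset Q'}\frac{r_S}{r_{Q'}}\|D_S\lambda\|_2^2 .
\]
Each $Q'$ is used for boundedly many $Q\in\cT$. So it suffices to sum the right
side over the family $\cT'$ of all cubes $Q'$ that meet $F$ and have size at
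most a small multiple of $R$. For $\lambda=\nu_j\sigma$ the bound follows from
orthogonality, since $\nu_j$ is bounded.

Let $\lambda=\omega$. The cubes of $\cT'$ and their children have density
$\omega(S)/\sigma(S)\lesssim1$. So orthogonality again bounds the terms with
$S\in\cT'$. Every other $S$ lies in a maximal cube $S_*$ that is disjoint from
$F$, and $\sum_{Q'\in\cT',\,Q'\supset S}r_S/r_{Q'}\lesssim r_S/r_{S_*}$. The
parent of $S_*$ meets $F$. Hence \eqref{eq:holder}, \eqref{eq:cfms} and
\eqref{eq:nondeg} show that the children of $S$ have density
$\lesssim(r_{S_*}/r_S)^{1-\gamma}$. Therefore
\[
\sum_{S\subset S_*}\frac{r_S}{r_{S_*}}\|D_S\omega\|_2^2
\lesssim\sum_{S\subset S_*}\Big(\frac{r_S}{r_{S_*}}\Big)^\gamma\omega(S)
\lesssim\omega(S_*)\lesssim\sigma(S_*).
\]
The cubes $S_*$ are disjoint subsets of $F_R$, so the lemma follows.
\end{proof}

\section{Square function estimates}\label{s:square}

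\subsection{Improvement of flatness}

\begin{lemma}\label{l:improve}
There is $c_0>0$ such that, for every sufficiently small $\theta>0$, there are
$\eps_0>0$ and $C_0$ with the following property. If $q\in F$,
$\cE(q,r)\le\eps_0$ and $z\in\Delta(q,c_0r)$, then
\[
\cE(z,\theta r)\le\tfrac12\cE(q,r)+C_0\,\alpha(q,r).
\]
\end{lemma}

\begin{proof}
Fix $\theta$ and suppose that the claim fails. Then there is a sequence of
configurations, with the same $L,U,\kappa,M$, such that
\[
\eps_n=\cE(q_n,r_n)\to0,\qquad
\cE(z_n,\theta r_n)>\tfrac12\eps_n+n\alpha_n,\qquad\alpha_n=\alpha(q_n,r_n).
\]
Since $\cE(z_n,\theta r_n)\lesssim_\theta\eps_n$, we have $\eps_n>0$ and
$r_n\le\alpha_n=o(\eps_n)$. Rescale at $(q_n,r_n)$ and pass to a subsequence
that converges to a model. Write $q$ for the origin of the chart. Let $\ell_n$
realize $\eps_n$, and put $v_n=G_n-\ell_n$. In this proof, $o(\cdot)$ terms may
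depend on $\theta$, but implicit constants do not.

\emph{Step 1: the geometry.} By Lemmas~\ref{l:trace} and~\ref{l:transv}, we
have $[\ell_n]\approx1$ and $|X_1\ell_n|\approx1$, and $\ell_n\to0$ uniformly
on $\Delta(q,1/3)$. Since $G_n\ge0$, the sign of $X_1\ell_n$ is positive. We
may assume that $\ell_n\to\ell$. In a fixed ball $B=B(q,c)$, the domains
$\Omega_n$ converge to $H=\{\ell>0\}$.

Let $H_n=\{\ell_n>0\}$. If $y\in B\cap(\Omega_n\triangle H_n)$, then
$|h(y)|+|\ell_n(y)|\lesssim|\ell_n(\hat y)|$. Let $\varphi\in C_c^\infty(B)$.
As $X_0$ is divergence free, $X_0(\ell_n\varphi)$ and $X_0(\ell_n^2\varphi)$
have integral zero over $H_n$. Integrating along lines over
$\Omega_n\triangle H_n$, and using $X_0\ell_n=O(r_n)$, we get
\begin{equation}\label{eq:drift}
\begin{split}
\Big|\int_{\Omega_n}X_0(\ell_n\varphi)\Big|
&\lesssim_\varphi\int_{\Delta(q,1/3)}(\ell_n^2+r_n|\ell_n|)\,d\sigma=o(\eps_n),\\
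\Big|\int_{\Omega_n}X_0(\ell_n^2\varphi)\Big|
&\lesssim_\varphi\int_{\Delta(q,1/3)}(|\ell_n|^3+r_n\ell_n^2)\,d\sigma
=o(\eps_n^2).
\end{split}
\end{equation}
The same bounds hold for any $\tilde\ell_n\in\cA$ with
$\tilde\ell_n-\ell_n=O(\eps_n)$ on $B$.

\emph{Step 2: the linearized problem.} Let $\bar k_n\in\R$ and
$\bar\nu_n\in\R^m$ be nearly optimal constants in the definition of $\alpha_n$.
The vectors $\bar\nu_n$ are bounded, because $\nu$ is. For
$[\tilde\ell]\lesssim1$ and $f$ supported in $\Delta(q,1)$,
\begin{equation}\label{eq:lambda}
\int f\,d\lambda_{\tilde\ell}=c_n(\tilde\ell)\int f\,d\sigma
+O(\alpha_n\|f\|_{q,1}),\qquad
c_n(\tilde\ell)=\bar k_n-\nabla\tilde\ell(q)\cdot\bar\nu_n .
\end{equation}
Using a fixed cutoff in \eqref{eq:weak}, together with \eqref{eq:drift}, we
find that $|c_n(\ell_n)|\lesssim\eps_n$. So we may assume that
$c_n(\ell_n)/\eps_n\to c_\infty$, with $|c_\infty|\lesssim1$.

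Let $w_n=v_n/\eps_n$. By \eqref{eq:int1}, a subsequence converges smoothly on
compact subsets of $H\cap B$ to a function $w$ with
$\int_{H\cap B}(w^2+|\nabla w|^2)\lesssim1$. Divide \eqref{eq:weak} by $\eps_n$
and pass to the limit. Thin layers near $\partial H$ contribute little, by the
Cauchy--Schwarz inequality. We obtain
\[
\int_H(\nabla w\cdot\nabla\varphi-wX_0\varphi)
=-c_\infty\int\varphi\,d\sigma_\infty,\qquad\sigma_\infty=X_11_H .
\]
In the model, $\nabla\ell$ is constant and $X_0\ell=0$. So $\ell$ satisfies the
same identity, with $|\nabla\ell|^2/X_1\ell$ in place of $c_\infty$. Hence $w$
minus a bounded multiple of $\ell$ solves the Neumann problem of
Lemma~\ref{l:neumann}. It follows that $w$ extends to a function of $C^2$ norm
$\lesssim1$ on a fixed neighborhood of $q$. Choose $c_0$ so that this
neighborhood and $B$ contain $B(q,4c_0)$, and let $\theta\le c_0$.

We claim that
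\begin{equation}\label{eq:strong}
\int_{\Omega_n\cap B(q,3c_0)}|w_n-w|^2
+\int_{\Delta(q,3c_0)}|w_n-w|^2d\sigma\longrightarrow0 .
\end{equation}
For small $t>0$ the convergence is uniform on $\{h\ge t\}$. On a line parallel
to $e_1$, the values of $w_n-w$ at heights in $[0,t]$ differ by at most
$t^{1/2}(\int_0^t|X_1(w_n-w)|^2)^{1/2}$. Integrate the square over the lines,
let $n\to\infty$, and then let $t\to0$. This proves \eqref{eq:strong}.

\emph{Step 3: the new affine function.} Let $\ell_n'\in\cA$ have the same value
and horizontal gradient as $w$ at $z_n$. By \eqref{eq:taylor},
$|w-\ell_n'|\lesssim\theta^2$ on $B(z_n,2\theta)$. Put
$\tilde\ell_n=\ell_n+\eps_n\ell_n'$ and
$\tilde v_n=G_n-\tilde\ell_n=\eps_n(w_n-\ell_n')$, and write
$V=\mu(B(z_n,\theta))$. By \eqref{eq:strong} and \eqref{eq:sigma}, for large
$n$,
\[
\int_{\Omega_n\cap B(z_n,2\theta)}\tilde v_n^2\lesssim\eps_n^2\theta^4V,
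\qquad
\int_{\Delta(z_n,2\theta)}|\tilde\ell_n|\,d\sigma\lesssim\eps_n\theta V .
\]
Let $\zeta$ be a cutoff supported in $B(z_n,2\theta)$ and equal to $1$ on
$B(z_n,\theta)$. We apply \eqref{eq:energy} to $\tilde\ell_n$ with
$\eta=\zeta^2$. Lemma~\ref{l:trace} gives
$\|\tilde\ell_n\eta\|_{q,1}\lesssim_\theta\eps_n$, and
$|c_n(\tilde\ell_n)|\lesssim\eps_n$. So \eqref{eq:lambda} bounds the boundary
term by $C\eps_n^2\theta V+o(\eps_n^2)$. The terms containing
$X_0(\tilde\ell_n^2\eta)$ and $L^*\tilde\ell_n$ are $o(\eps_n^2)$. After
absorbing the cross term we have
\[
\int_{\Omega_n}|\nabla\tilde v_n|^2\zeta^2
\lesssim\theta^{-2}\int_{\Omega_n\cap B(z_n,2\theta)}\tilde v_n^2
+\eps_n^2\theta V+o(\eps_n^2)\lesssim\eps_n^2\theta V .
\]
Thus $\cE(z_n,\theta r_n)^2\le C\theta\eps_n^2$ for large $n$, with $C$
independent of $\theta$. This is a contradiction if $C\theta<1/4$.
\end{proof}

\subsection{Existence of flat balls}

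\begin{lemma}\label{l:flat}
For every $\eps>0$ there is $n_1$ with the following property. Let $z\in\Sigma$
and $r\le1/n_1$, and suppose that every point of $\Delta(z,2r)$ is within
$r/n_1$ of $F$. Then there is a ball $B(q,\rho)\subset B(z,r)$ with
$q\in\Sigma$, $\rho\ge r/n_1$ and $\cE(q,\rho)\le\eps$.
\end{lemma}

\begin{proof}
Suppose that the claim fails for $n_1=n$, for every $n$, and rescale at
$(z_n,r_n)$. By \eqref{eq:nondeg}, $\sup_{B(q,\rho)}G_n\approx\rho$ for
$q\in\Delta(z_n,1)$ and $2/n\le\rho\le1$. In particular
$G_n\lesssim\delta+1/n$ near the origin. Using \eqref{eq:int1}, we may assume
that $\psi_n\to\psi$ and $G_n\to G$ uniformly near the origin of the chart.

Minimize $\psi(\xi')+K|\xi'|^2$, with $K$ large. This produces a point $q_0$ of
the limit graph, close to the origin, and a smooth function
$f=\xi_1+K|\xi'|^2-\mathrm{const}$ such that
\[
f(q_0)=0,\qquad f\ge\xi_1-\psi(\xi')\quad\text{near }q_0 .
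\]
Above the limit graph we have $G\lesssim\xi_1-\psi\le f$. For each small $\rho$
there is also a point within Euclidean distance $C\rho$ of $q_0$ at which
$G\gtrsim\rho$. Hence
\[
\Lambda=\limsup G(x)/f(x)\in(0,\infty),
\]
where $x\to q_0$ from above the graph. Choose $x^i\to q_0$ realizing this
limit, and put $t_i=f(x^i)$. The height of $x^i$ above the graph is comparable
to $t_i$.

Choose $n=n(i)$ so large that $1/n$, $\|G_n-G\|_\infty$ and
$\|\psi_n-\psi\|_\infty$ are all $o(t_i)$. We now work in the configuration
with index $n(i)$, where $\delta(x^i)\approx t_i$. Fix a large constant $A$. By
\eqref{eq:taylor} there is $\ell_i\in\cA$, with bounded gradient, such that
$f=\ell_i+O(t_i^2)$ on $B(x^i,At_i)$. The functions
$u_i=(\Lambda\ell_i-G_n)/t_i$ are bounded on $\Omega_n\cap B(x^i,At_i)$, and
there they satisfy
\[
u_i\ge-o(1),\qquad t_i^2L^*u_i=o(1),\qquad u_i(x^i)=o(1).
\]
Let $q^i$ be the boundary point that Lemma~\ref{l:access} associates with $x^i$
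and $L^*$. Let $y\in\Omega_n\cap B(q^i,ct_i)$ satisfy $\delta(y)\ge\eta t_i$,
and let $\eta'\ll\eta$. Stop the diffusion from $x^i$ when it hits
$B(y,\eta't_i)$ or leaves $\Omega_n\cap B(x^i,At_i)$. It\^o's formula gives
$\inf_{B(y,\eta't_i)}u_i\le o(1)$, uniformly in $y$. By \eqref{eq:int1},
$u_i(y)\le C\eta'/\eta+o(1)$. Since $\eta'$ is arbitrary, $u_i\to0$ uniformly
on the set of such $y$, for each fixed $\eta$.

Now use $\Lambda\ell_i$ in the definition of $\cE(q^i,ct_i/2)^2$. By
\eqref{eq:int1}, the region $\{\delta\ge2\eta t_i\}$ contributes $o(1)$. The
remaining strip has relative measure $O(\eta)$. Cover it by balls of radius
comparable to $\eta t_i$, centered on $\Sigma$. On these balls
$G_n\lesssim\eta t_i$, so by Caccioppoli's inequality the strip contributes
$O(\eta)$. Hence $\cE(q^i,ct_i/2)\to0$. Since $t_i\gg1/n(i)$, this is a
contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{p:nec}}
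Fix $\theta$ as in Lemma~\ref{l:improve}, equal to a power of the ratio between
consecutive dyadic sizes. Keep only a sequence of generations whose sizes have
ratio $\theta$; the words child and descendant refer to these. Fix $A$ so large
that $\operatorname{diam}Q+r_Q<\frac12c_0Ar_Q$ for all cubes. Let
$\cT=\bigcup_{j\ge0}\cT_j$ consist of the cubes that meet $F$ and satisfy
$Ar_Q\le cR$, arranged by generation. Choose $q_Q\in Q\cap F$ and put
\[
\cE(Q)=\cE(q_Q,Ar_Q),\qquad\alpha(Q)=\alpha(q_Q,Ar_Q).
\]
Call $Q\in\cT$ \emph{flat} if $\cE(Q)\le\eps_0$. By Lemma~\ref{l:improve}, if
$Q$ is flat and $Q'\in\cT$ is a child of $Q$, then
\begin{equation}\label{eq:step}
\cE(Q')\le\tfrac12\cE(Q)+C_0\alpha(Q).
\end{equation}

We first show that the non-flat cubes satisfy a packing estimate. By
Lemma~\ref{l:flat}, there are an integer $n$ and a number $r_1>0$ with the
following property. If $r_Q\le r_1$ and all descendants of $Q$ within $n$
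generations belong to $\cT$, then one of these descendants is flat. Indeed,
apply that lemma to a ball around $z_Q$ whose double meets $\Sigma$ only inside
$Q$. Then take the largest cube $Q'\ni q$ with
$Ar_{Q'}+\operatorname{diam}Q'\le\rho$. It satisfies
$\cE(Q')\lesssim_\theta\eps\le\eps_0$ if $\eps$ is small.

Call $Q\in\cT$ \emph{bad} if $r_Q>r_1$, or if $Q$ or one of its descendants
within $n$ generations either lies outside $\cT$ or has
$\alpha>\eps_0/(2C_0)$. The maximal descendants outside $\cT$ are disjoint.
Together with Lemma~\ref{l:alpha}, this gives
$\sum_{Q\text{ bad}}\sigma(Q)\lesssim\sigma(F_R)$.

Suppose that $Q$ is not bad. If $Q$ is flat, then by \eqref{eq:step} all of its
descendants $n$ generations down are flat. If $Q$ is not flat, then for the
same reason the flat cubes $n$ generations down cover a fixed proportion
$c_1\in(0,1]$ of $Q$. Let $a_j$, $b_j$ and $e_j$ be the total measures of the
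flat, the non-flat and the bad cubes of $\cT_j$. We have shown that
\[
a_{j+n}\ge a_j+c_1b_j-e_j .
\]
Since $0\le a_j\le\sigma(F_R)$, summation in $j$ gives
$c_1\sum_jb_j\le n\sigma(F_R)+\sum_je_j\lesssim\sigma(F_R)$.

Now let $S_k$ be the sum of $\cE(Q)^2\sigma(Q)$ over
$Q\in\cT_0\cup\dots\cup\cT_k$. For children of flat cubes we use
\eqref{eq:step}, in the form
$\cE(Q')^2\le\frac12\cE(Q)^2+2C_0^2\alpha(Q)^2$. For all other cubes we use
$\cE\lesssim1$. This gives
\[
S_k\le\tfrac12S_k+C\sum_{Q\in\cT}\alpha(Q)^2\sigma(Q)
+C\sum_jb_j+C\sigma(F_R).
\]
Hence $\sum_{Q\in\cT}\cE(Q)^2\sigma(Q)\lesssim\sigma(F_R)$. By
Lemma~\ref{l:trace}, $\beta(q,r)\lesssim\cE(Q)$ whenever $q\in Q\in\cT$ and
$\theta r_Q\le r\le r_Q$. This proves the proposition. \qed

\section{An approximate Green function}\label{s:green}

In this section $\Sigma$ is any $L$-Lipschitz graph. For $K\ge1$ and
$x\in\Omega$, put
\[
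b_K(x)=\beta(\hat x,Kh(x))+h(x).
\]

\begin{proposition}\label{p:approx}
There are a structural constant $K$, and a function $g$ and a field $\bF$ that
are smooth in $\Omega$ near $0$, such that
\[
g\approx\delta,\qquad|\nabla g|\lesssim1,\qquad|\bF|\lesssim b_K,\qquad
L^*g=\dv\bF+O(1).
\]
\end{proposition}

The essential point is that the right side contains no term of the form
$X_0F_0$. Such a term could not be absorbed in
Subsection~\ref{ss:log}.

Let $\cS^k$ be the class of smooth functions $f$ on $\Omega$ near $0$ with
$|Pf|\lesssim_P\delta^{k-|P|}$ for every word $P$. Let $\cN^k$ be the subclass
of those with $|Pf|\lesssim_P\delta^{k-|P|}b_K$ for some $K$. Then
$\cS^j\cdot\cN^k\subset\cN^{j+k}$. We also use
\begin{align*}
\cC&=\{a\in\cS^0:\ Pa\in\cN^{-|P|}\text{ for all nonempty words }P\},\\
\cD&=\{\dv\bF+X_0F_0+f:\ F_1,\dots,F_m\in\cN^0,\ F_0\in\cN^1,\
f\text{ bounded}\}.
\end{align*}
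The class $\cC$ is closed under products and under composition with smooth
functions. By looking at the leftmost letter of a word, we see that
\begin{equation}\label{eq:word}
P\,\cN^k\subset\cD\qquad\text{if }|P|=k+1\ge1 .
\end{equation}
A smooth vector field $Y$ is a smooth combination of the $X_I$ with
$|I|\le k_*$. Hence
\begin{equation}\label{eq:high}
Yf\text{ is bounded if }f\in\cS^k\text{ and }k\ge k_* .
\end{equation}

\subsection{An adapted distance}
Take a Whitney covering of $\Omega$ near $0$ by balls
$B_i=B(x^i,\delta(x^i)/4)$ of bounded overlap. Let $\varphi_i\in
C_c^\infty(B_i)$ be a nonnegative partition of unity with
$|P\varphi_i|\lesssim\delta^{-|P|}$. Write $q^i$ for the foot of $x^i$, and put
$s_i=h(x^i)$. Fix $K_0$ so large that $\Delta(q^i,K_0s_i/2)$ contains the feet
of all points of all $B_j$ that meet $B_i$. Put $\beta_i=\beta(q^i,K_0s_i)$.

There are $\ell_i\in\cA$ such that
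\begin{equation}\label{eq:elli}
X_1\ell_i=1,\quad[\ell_i]\lesssim1,\quad\ell_i\approx\delta\text{ on }B_i,\quad
\fint_{\Delta(q^i,K_0s_i)}\ell_i^2\,d\sigma\lesssim s_i^2\beta_i^2 .
\end{equation}
If $\beta_i$ is small, take the optimal $\ell$ for $\beta_i$ and put
$\ell_i=\ell/X_1\ell$. The claims then follow from Lemma~\ref{l:transv} and the
formula $\ell_i(y)=\ell_i(\hat y)+h(y)$. Otherwise take
$\ell_i=x_1-x_1(x^i)+Cs_i$.

Suppose that $B_i$ meets $B_j$. The function $\ell_i-\ell_j$ is constant on
lines parallel to $e_1$. So \eqref{eq:elli} bounds its mean square on $B_i$,
and since it is affine,
\[
\sup_{B_i}|\ell_i-\ell_j|+s_i[\ell_i-\ell_j]\lesssim s_i(\beta_i+\beta_j).
\]
Define $D=\sum_i\varphi_i\ell_i$. On $B_i$ we have
$D-\ell_i=\sum_j\varphi_j(\ell_j-\ell_i)$, and $|P\ell_i|\lesssim1$ for
nonempty words $P$. Therefore
\begin{equation}\label{eq:D}
D\approx\delta,\qquad D\in\cS^1,\qquad X_1D-1\in\cN^0,\qquad
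PD\in\cN^{1-|P|}\quad(|P|\ge2).
\end{equation}
In particular $X_jD\in\cC$ for $1\le j\le m$.

\subsection{Proof of Proposition \ref{p:approx}}

\emph{Step 1: if $|I|=k+1\ge2$ and $a\in\cC$, then $X_I(D^ka)\in\cD$.} For
$k\ge k_*$ this follows from \eqref{eq:high}. We proceed by downward induction
on $k$. By \eqref{eq:D}, $(k+1)D^ka-X_1(D^{k+1}a)\in\cN^k$, and $X_I$ maps this
difference into $\cD$ by \eqref{eq:word}. Moreover,
\[
X_IX_1(D^{k+1}a)=X_1X_I(D^{k+1}a)+[X_I,X_1](D^{k+1}a).
\]
The first term on the right lies in $\cD$, since $X_I(D^{k+1}a)\in\cN^0$ by
\eqref{eq:D}. The second lies in $\cD$ by the induction hypothesis.

\emph{Step 2: a first approximation.} Let $\chi$ be a smooth positive function
with $\chi(t)=1/t$ for $t\ge1/2$. Put $a=\chi(|\nabla D|^2)\in\cC$ and
$g_0=aD\approx\delta$. The function $a|\nabla D|^2-1$ belongs to $\cC$. It
vanishes unless $|X_1D-1|\ge1/4$, so it belongs to $\cN^0$. Consider the
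antisymmetric matrix
\[
A_{ij}=aD\,(\delta_{i1}X_jD-\delta_{j1}X_iD),\qquad1\le i,j\le m,
\]
where $\delta_{ij}$ is the Kronecker symbol. Modulo $\cN^0$ we have
\[
\sum_iX_iA_{ij}\equiv aX_1D\,X_jD-\delta_{j1}a|\nabla D|^2
\equiv X_jg_0-\delta_{j1}.
\]
Hence, modulo $\cD$,
\[
\dv\nabla g_0\equiv\sum_{i,j}X_jX_iA_{ij}=\frac12\sum_{i,j}[X_j,X_i]A_{ij}.
\]
By Step 1 with $k=1$, the last sum and $X_0g_0$ both lie in $\cD$. So
\begin{equation}\label{eq:g0}
L^*g_0=\dv\bF'+X_0F_0+O(1),\qquad F'_j\in\cN^0,\quad F_0\in\cN^1 .
\end{equation}

\emph{Step 3: removal of the drift term.} Let $n=k_*$. We claim that
\begin{equation}\label{eq:removal}
F_0=X_1^nW+e,\qquad W\in\cN^{n+1},\quad e\in\cN^1,\quad|e|\le g_0/2 .
\end{equation}
Use a dyadic partition of unity in the variable $D$ to write $F_0=\sum_kf_k$
near $\Sigma$. Here $f_k$ is supported where $2^{k-1}\le D\le2^{k+1}$. Let
$\mathcal If(x)=\int_0^{h(x)}f(\hat x+te_1)\,dt$. Let $K_1\ge4$ be large, and
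let $\chi_k$ be a fixed smooth function of $D/(K_12^k)$ that equals $1$ for
$D\le K_12^k$ and $0$ for $D\ge2K_12^k$. Put
\[
W=\sum_k\chi_k\,\mathcal I^nf_k .
\]
The $k$th term is supported where $2^k\lesssim\delta\lesssim K_12^k$. In a
chart at scale $K_12^k$, the operator $\mathcal I$ is integration in $\xi_1$,
and it commutes with all derivatives when applied to functions that vanish near
$\Sigma$. The points of the segment below $x$ have the same foot as $x$. It
follows that $W\in\cN^{n+1}$, with constants depending on $K_1$. Hence
$e=F_0-X_1^nW\in\cN^1$. By the Leibniz rule,
\[
e=-\sum_k\sum_{j=1}^n\binom nj(X_1^j\chi_k)\,\mathcal I^jf_k .
\]
A term is nonzero only where $\delta\approx K_12^k$. There
\[
|X_1^j\chi_k|\lesssim(K_12^k)^{-j},\qquad
|\mathcal I^jf_k|\lesssim2^{2k}(K_12^k)^{j-1},
\]
with constants independent of $K_1$. Thus $|e|\lesssim\delta/K_1^2$, and
\eqref{eq:removal} holds when $K_1$ is large.

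Commuting $X_1$ to the left $n$ times gives $X_0X_1^n=X_1P+Y$. Here $P$ is a
linear combination of words of weight $n+1$, and $Y$ is a vector field. We have
$PW\in\cN^0$, and $YW$ is bounded by \eqref{eq:high}. Put $g=g_0+e$. By
\eqref{eq:g0},
\[
L^*g=\dv(\bF'+\nabla e)+X_0(F_0-e)+O(1)
=\dv(\bF'+\nabla e)+X_1(PW)+O(1).
\]
This proves the proposition. \qed

\subsection{A lower bound for harmonic measure}\label{ss:log}

\begin{lemma}\label{l:log}
For every $M\ge1$ there are $\eta,c>0$ with the following property. Let
$\Delta=\Delta(z,\rho)$, and let $E\subset\Delta$ be a compact set with
\[
\sigma(\Delta\setminus E)\le\eta\,\sigma(\Delta),\qquad
\int_E\int_0^\rho\beta(q,r)^2\,\frac{dr}r\,d\sigma(q)\le M\sigma(\Delta).
\]
Then $\omega^y(E)\ge c$ for some $y\in\Omega\cap B(z,\rho)$ with
$\delta(y)\ge c\rho$.
\end{lemma}

\begin{proof}
It suffices to prove the conclusion for $u=u_f$, where $f$ is continuous with
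compact support, $0\le f\le1$, and $f=1$ on $E$. Indeed, if $f\downarrow1_E$,
then $u_f(y)\to\omega^y(E)$ locally uniformly. For $\eps\in(0,1)$ put
\[
w=\log\frac{1+\eps}{u+\eps},\qquad\Lambda=\log(1+1/\eps).
\]
Then $0\le w\le\Lambda$ and $Lw=|\nabla w|^2$, and $w$ vanishes continuously on
$E$.

\emph{The lateral cutoff.} Let $E'$ be the set of
$q\in E\cap\Delta(z,\rho/2)$ such that $E$ has density at least $1/2$ in
$\Delta(q,r)$ for all $r<\rho/2$. By the maximal theorem,
$\sigma(\Delta(z,\rho/2)\setminus E')\lesssim\eta\sigma(\Delta)$. Call $i$
\emph{selected} if $B_i$ contains a point whose foot is in $E'$. Let $\zeta_1$
be the sum of the selected $\varphi_i$. Let $\zeta_0$ be a cutoff supported in
$B(z,2c_2\rho)$ and equal to $1$ on $B(z,c_2\rho)$, where $c_2$ is a small
structural constant. Put $\zeta=\zeta_0\zeta_1$.

Let $\mathcal O=\supp\zeta_0\cap\supp\nabla\zeta_1$. This set is covered by
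unselected balls $B_j$ that meet a selected ball. For such $j$,
\eqref{eq:flow} shows that $d(\cdot,E')\approx s_j$ on $\Delta(q^j,cs_j)$.
These surface balls therefore have bounded overlap, and they lie in
$\Delta(z,\rho/2)\setminus E'$. By \eqref{eq:sigma},
\begin{equation}\label{eq:saw}
\int_{\mathcal O}\delta^{-1}\lesssim\eta\,\sigma(\Delta).
\end{equation}
If $i$ is selected, then $E$ occupies a fixed proportion of
$\Delta(q^i,Cs_i)$. So, with $g$ and $\bF$ as in Proposition~\ref{p:approx},
\begin{equation}\label{eq:Fcarl}
\int_{\supp\zeta\cap\{g\le c_3\rho\}}\frac{|\bF|^2}{\delta}
\lesssim M\sigma(\Delta)
\end{equation}
for a small structural constant $c_3$.

Let $n$ be a large integer. By \eqref{eq:Fcarl}, the pigeonhole principle and
the Cauchy--Schwarz inequality, there is $T=2^{-j}\rho$ with $n\le j\le2n$ such
that
\begin{equation}\label{eq:pigeon}
\frac1T\int_{\{T\le g\le2T\}}\zeta|\bF|\lesssim(M/n)^{1/2}\sigma(\Delta).
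\end{equation}

\emph{The test function.} Fix $0\le\vartheta\in C_c^\infty((1,2))$ with
integral $1$. For $0<t\ll T$, define $\Psi$ by
\[
\Psi(0)=\Psi'(0)=0,\qquad
\Psi''(s)=t^{-1}\vartheta(s/t)-T^{-1}\vartheta(s/T).
\]
Then $0\le\Psi'\le1$, $\Psi'(s)=0$ for $s\ge2T$, and $\Psi(s)\le\min(s,2T)$.
Also $\Psi'(s)^2\lesssim\Psi(s)/s$. For $s\le3t$ this follows from
$(\Psi'^2)'\lesssim\Psi'/t$, and for $3t\le s\le2T$ it follows from
$\Psi(s)\gtrsim s$.

The function $\zeta\Psi(g)$ has compact support in $\Omega$. By
Proposition~\ref{p:approx},
\[
L^*(\zeta\Psi(g))=\dv(\zeta\Psi'\bF)
+\zeta\Psi''(|\nabla g|^2-\bF\cdot\nabla g)+\mathcal R,
\]
where
\[
\mathcal R=\Psi'(2\nabla g-\bF)\cdot\nabla\zeta+\Psi L^*\zeta+O(\zeta\Psi').
\]
By \eqref{eq:saw}, $\int|\mathcal R|\lesssim(\eta+T/\rho)\sigma(\Delta)$.
Multiply by $w$ and integrate. Since $Lw=|\nabla w|^2$,
\[
\int\zeta\Psi|\nabla w|^2=-\int\zeta\Psi'\,\bF\cdot\nabla w
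+\int w\zeta\Psi''(|\nabla g|^2-\bF\cdot\nabla g)+\int w\mathcal R .
\]
By Young's inequality and \eqref{eq:Fcarl}, the first term on the right is at
most the left side plus $CM\sigma(\Delta)$.

The part of $\Psi''$ at height $t$ contributes $o(1)$ as $t\to0$. Indeed, it is
supported in a set of measure $\lesssim t\sigma(\Delta)$ lying within $Ct$ of
$E$, and there $w\to0$ uniformly. Using \eqref{eq:pigeon}, we conclude that
\begin{equation}\label{eq:top}
\frac1T\int w\,\zeta\,\vartheta(g/T)|\nabla g|^2
\lesssim\Big(M+\Lambda\big(\eta+2^{-n}+(M/n)^{1/2}\big)\Big)\sigma(\Delta).
\end{equation}

\emph{Conclusion.} On the line above any $q\in E'\cap\Delta(z,c_2\rho/2)$, the
function $g$ passes from $0$ to $2T$ on a segment of length $\lesssim T$, and
$\zeta=1$ on this segment. By the Cauchy--Schwarz inequality, the integral of
$\vartheta(g/T)|X_1g|^2$ over the segment is $\gtrsim T$. For small $\eta$ it
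follows that
\[
\frac1T\int\zeta\,\vartheta(g/T)|\nabla g|^2\gtrsim\sigma(\Delta).
\]
Fix $n$ large and $\eta$ small, independently of $\eps$. Then \eqref{eq:top}
gives a point $y\in B(z,\rho)$ with $\delta(y)\approx T$ and
$w(y)\le CM+\Lambda/2$. Thus $u(y)+\eps\ge e^{-CM}\eps^{1/2}$. Choosing
$\eps=\frac14e^{-2CM}$, we obtain $u(y)\ge\eps$.
\end{proof}

\section{Proof of the main results}\label{s:final}

Condition (iii) of Theorem~\ref{t:main} is unchanged when $X_0$ is replaced by
$-X_0$. So it is enough to prove that (i), (ii) and (iii) are equivalent.

\subsection{Step 1: (i) implies (ii)}
Let $z\in\Sigma$ be a point nearest to $x$. Then $|u_f(x)|\le N_*u_f(q)$ for
all $q\in\Delta(z,\delta(x))$. Hence
$|\int f\,d\omega^x|\lesssim\sigma(\Delta(z,\delta(x)))^{-1/p}\|f\|_p$. Duality
and the doubling of $\sigma$ give \eqref{eq:poisson}, with a smaller $R_0$.

\subsection{Step 2: (ii) implies (iii)}
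Let $Q$ be a small cube near $0$, and choose
$\Delta=\Delta(z_Q,\rho)\subset Q$ with $\rho\approx r_Q$. Let $\eta$ be a
small structural constant. Take $\phi\ge0$ supported in
$B(z_Q+\eta\rho e_1,\kappa\eta\rho/2)$, with $\int\phi=\sigma(\Delta)$, and
define $\omega$ by \eqref{eq:Gdef}. Lemma~\ref{l:exit} gives
$\omega(\Delta)\ge\sigma(\Delta)/2$. By \eqref{eq:poisson},
\begin{equation}\label{eq:holderE}
\omega(E)\lesssim\sigma(\Delta)\big(\sigma(E)/\sigma(\Delta)\big)^{1/p},
\qquad E\subset\Delta .
\end{equation}

We remove two sets from $\Delta$. The first is the set of $q$ with
$\omega(\Delta(q,r))>M_1\sigma(\Delta(q,r))$ for some $r\le\rho$. By the
maximal theorem and \eqref{eq:holderE}, its $\omega$-measure is
$\lesssim M_1^{-1/p}\sigma(\Delta)$. The second is the union of the maximal
cubes $S\subset Q$ with $\omega(S)<\sigma(S)/M_1$. Its $\omega$-measure is at
most $\sigma(Q)/M_1$.

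Fix $M_1$ large. By \eqref{eq:holderE}, the remainder contains a compact set
$F$ with $\sigma(F)\gtrsim\sigma(Q)$. Every $\Delta(q,r)$ with $q\in F$ and
$r\le\rho$ contains a cube $S\ni q$ of comparable measure. So
Proposition~\ref{p:nec} applies, with $R=\kappa\eta\rho/2$ and
$M\approx M_1$.

Put $a_S=\beta(z_S,Cr_S)^2$ for a large $C$. By Chebyshev's inequality, every
small cube $Q$ near $0$ has a subset of measure $\gtrsim\sigma(Q)$ on which
$\sum_{S\subset Q}a_S1_S\lesssim1$. By the John--Nirenberg--Str\"omberg lemma
\cite[Part IV, Lemma 1.12]{DS}, this property implies
$\sum_{S\subset Q}a_S\sigma(S)\lesssim\sigma(Q)$ for all such $Q$. This is
\eqref{eq:carleson}.

\subsection{Step 3: (iii) implies (i)}
Put $\Delta_x=\Delta(\hat x,C_1\delta(x))$, where $C_1$ is a large structural
constant. We claim that there are $\eta,c,R_1>0$ such that, for
$x\in\Omega\cap B(0,R_1)$ and Borel sets $E\subset\Sigma$,
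\begin{equation}\label{eq:crit}
\sigma(\Delta_x\setminus E)\le\eta\,\sigma(\Delta_x)
\quad\Longrightarrow\quad\omega^x(E)\ge c .
\end{equation}
Let $\Delta(z,c\delta(x))\subset\Delta_x$ be given by Lemma~\ref{l:access}.
Apply Lemma~\ref{l:log} on this surface ball, to a large compact subset of $E$.
We obtain a point $y$ with $\delta(y)\gtrsim\delta(x)$ and
$\omega^y(E)\gtrsim1$. By \eqref{eq:int1}, the lower bound persists on a ball
around $y$ of radius comparable to $\delta(x)$. Lemma~\ref{l:access} and the
strong Markov property now give \eqref{eq:crit}.

Let $\eta'\ll\eta$. For a relatively open set $O\subset\Delta(0,R_1/2)$, put
\[
T(O)=\{x\in\Omega\cap B(0,R_1):\sigma(O\cap2\Delta_x)>\eta'\sigma(2\Delta_x)\},
\qquad O^+=\bigcup_{x\in T(O)}2\Delta_x .
\]
Then $O^+$ is open and contains $O$. By the maximal theorem,
$\sigma(O^+)\le C_2\sigma(O)$ for some $C_2>1$. By doubling, $T(O)$ and $O^+$
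lie within distance $C\sigma(O)^{1/n_0}$ of $O$, for some $n_0$.

Suppose that $T(O)\subset B(0,R_1/2)$, and let $y\in\Omega\cap\partial T(O)$.
Comparison with nearby points inside and outside $T(O)$ shows that
$\Delta_y\subset O^+$ and $\sigma(O\cap\Delta_y)\le\eta\sigma(\Delta_y)$. So
$\omega^y(O^+\setminus O)\ge c$ by \eqref{eq:crit}. All points of $\Omega$ near
a point of $O$ belong to $T(O)$. Hence a path that starts outside $T(O)$ and
exits $\Omega$ in $O$ must first meet $\Omega\cap\partial T(O)$. By the strong
Markov property, $\omega^x(O^+\setminus O)\ge c\,\omega^x(O)$. That is,
\begin{equation}\label{eq:gain}
\omega^x(O)\le(1+c)^{-1}\omega^x(O^+),\qquad x\in\Omega\setminus T(O).
\end{equation}

Let $R_0\ll R_1$ and $\Delta_0=\Delta(0,R_0)$. Let $O_0\subset\Delta_0$ be
open, and put $O_{j+1}=O_j^+$. Suppose first that $C_2^k\sigma(O_0)\le\eps_1$,
where $\eps_1$ is a small constant. Summing a geometric series, we see that
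$T(O_j)\subset B(0,R_1/2)$ for all $j<k$. Let $q\in\Delta_0\setminus O_k$, and
let $d(x,q)<2\delta(x)<2R_0$. Then $q\in\Delta_x$, so $x\notin T(O_j)$ for
$j<k$. By \eqref{eq:gain}, $\omega^x(O_0)\le(1+c)^{-k}$. Therefore
\[
\sigma\{q\in\Delta_0:N_*u_{1_{O_0}}(q)>(1+c)^{-k}\}\lesssim C_2^k\sigma(O_0).
\]
If $C_2^k\sigma(O_0)>\eps_1$, this bound is trivial.

By outer regularity the bound extends to Borel sets. So the sublinear operator
$f\mapsto N_*u_f$ is of restricted weak type $(p_0,p_0)$ on $\Delta_0$, where
$p_0>1$ satisfies $(1+c)^{p_0}\ge C_2$. It is also bounded on $L^\infty$. By
interpolation it is bounded on $L^p$ for $p>p_0$. This completes the proof of
Theorem~\ref{t:main}. \qed

\subsection{Proof of Theorem \ref{t:pointwise}}
Let $\omega$ be as in \eqref{eq:Gdef}. Consider the set where the absolutely
continuous part of $\omega$ has positive density. By the differentiation
theorem, it is covered, up to a $\sigma$-null set, by countably many compact
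sets to which Proposition~\ref{p:nec} applies. So $J<\infty$ almost everywhere
on it, and $\omega$ is singular on $\Delta_0\cap\{J=\infty\}$.

Apply this to countably many functions $\phi$ whose positivity sets cover
$\Omega\cap U$. We obtain a $\sigma$-null set $Z_0$ such that
$E_0=(\Delta_0\cap\{J=\infty\})\setminus Z_0$ has zero harmonic measure in
$\Omega\cap U$ from almost every pole. By continuity, this holds from every
pole. A path that exits $\Omega$ in $E_0$ stays in $\Omega\cap U$ from some
rational time until $\tau$. So the Markov property gives $\omega^x(E_0)=0$ for
all $x\in\Omega$. This proves (a).

For (b), choose a compact subset of $E$ with positive measure on which $J$ is
bounded. Then apply Lemma~\ref{l:log} in a small ball around a density point of
that subset. \qed

\subsection{Proof of Corollary \ref{c:kolm}}
The Galilean translations and the dilations
$(v,y,t)\mapsto(\lambda v,\lambda^3y,\lambda^2t)$ preserve $L$, $d$ and
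$\sigma$ up to constant factors. They also preserve $\cA$ and $\kappa$. So
Theorem~\ref{t:main} applies, with the same constants, to every translate and
dilate of $\Omega$ whose boundary contains $0$. Global solvability thus gives
\eqref{eq:carleson} on every ball. Conversely, \eqref{eq:carleson} gives the
$L^p$ estimate for every $R_0$, with fixed $p$ and $C$, and we let
$R_0\to\infty$. \qed

\appendix
\section{The Neumann problem in a model}\label{s:app}

\begin{lemma}\label{l:neumann}
In a model, let $\ell\in\cA$ be nonconstant with $\ell(0)=0$, and put
$H=\{\ell>0\}$. Let $V$ be a Euclidean ball centered at $0$. Suppose that
$w,\nabla w\in L^2(H\cap V)$ and
\[
\int_H(\nabla w\cdot\nabla\varphi-wX_0\varphi)=0
\qquad\text{for all }\varphi\in C_c^\infty(V).
\]
Then $w$ is smooth up to $\partial H$ in a smaller ball $V'$, and
$\|w\|_{C^2(\overline H\cap V')}\le C\|w\|_{L^2(H\cap V)}$. The ball $V'$ and
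the constant $C$ depend only on $L$ and $V$.
\end{lemma}

\begin{proof}
We first lift the problem to a group, in the spirit of \cite{RS}. Let
$\mathfrak g$ be the free Lie algebra on generators $Y_0$ of weight $2$ and
$Y_1,\dots,Y_m$ of weight $1$, modulo the brackets of weight greater than
$k_*$. Let $\mathbb G$ be its simply connected group. In a model,
$Y_j\mapsto X_j$ extends to a Lie algebra homomorphism. Let $\pi(\exp Y)$ be
the point reached from $0$ at time one by the flow of the image of $Y$. Near
the identity, $\pi$ is a submersion, uniformly over all models, and it carries
the left invariant field $Y_j$ to $X_j$.

For a test function $\varphi$ on $\mathbb G$, define $\varphi_*$ by
$\int(f\circ\pi)\varphi\,dg=\int f\varphi_*\,d\mu$. Then $\varphi_*$ is a test
function. Since all the fields are divergence free,
$(Y_j\varphi)_*=X_j\varphi_*$. So $w\circ\pi$ solves the same problem on
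$\mathbb G$, and $\ell\circ\pi$ is the restriction of a homomorphism to $\R$.
It suffices to prove the lemma on $\mathbb G$.

Rotate $Y_1,\dots,Y_m$ and normalize $\ell$, so that $Y_1\ell=1$ and
$Y_j\ell=0$ for $j\ne1$. Let $\mathbb W$ be the subgroup $\{\ell=0\}$, and use
coordinates $(\xi,s)\mapsto\xi\exp(sY_1)$ with $\xi\in\mathbb W$. Then
$\ell=s$ and $Y_1=\partial_s$, and the other $Y_j$ contain only derivatives in
$\xi$. Left translations by $\mathbb W$ preserve the problem. So we may mollify
$w$ on the left over $\mathbb W$, prove uniform estimates, and pass to the
limit. After mollification $w$ is smooth in $\xi$. The equation
\begin{equation}\label{eq:normal}
\partial_s^2w=-\sum_{j\ge2}Y_j^2w+Y_0w
\end{equation}
then shows that $w$ is smooth up to $s=0$.

Let $u=Tw$, where $T$ is a product of right invariant fields generated by the
Lie algebra of $\mathbb W$. Then $u$ is again a smooth solution of the Neumann
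problem. By the scaled interior estimates on $\mathbb G$, we have
$|u|\lesssim s^{-n}\|w\|_{L^2}$ near the identity, for some $n=n(T)\ge2$. Let
$\zeta$ be a cutoff. Since $Y_0$ is tangent to $\partial H$, testing with
$u\zeta^{2n+2}$ gives
\[
\int_H|\nabla u|^2\zeta^{2n+2}\lesssim\int_Hu^2\zeta^{2n}.
\]
Combine this with $\int_H\partial_s(su^2\zeta^{2n})=0$ and the
Cauchy--Schwarz inequality. We get
\[
\int_Hu^2\zeta^{2n}\lesssim\int_Hs^2u^2\zeta^{2n-2}
\le\Big(\int_Hu^2\zeta^{2n}\Big)^{1-1/n}
\Big(\int_{H\cap\supp\zeta}s^{2n}u^2\Big)^{1/n}.
\]
Hence $\int_H(u^2\zeta^{2n}+|\nabla u|^2\zeta^{2n+2})\lesssim\|w\|_{L^2}^2$.

So all $\xi$-derivatives of $w$ and of $\partial_sw$ are bounded in $L^2$ up to
the boundary. By \eqref{eq:normal}, so are all other derivatives. The Sobolev
embedding completes the proof.
\end{proof}

\end{document}
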